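\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\def\R{{\mathbb R}}
\def\curl{\operatorname{curl}}
\def\dv{\operatorname{div}}
\def\diag{\operatorname{diag}}
\def\Op{\operatorname{Op}}
\def\meas{\operatorname{meas}}

\title[Stable loss of regularity for systems with multiplicities]
{Conical refraction, chaotic rays and stable loss of regularity
for systems with multiplicities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It is shown that in three space dimensions the $L^p$ estimate of Seeger,
Sogge and Stein fails for open sets of symmetric hyperbolic systems with
double characteristics, and in particular for Maxwell equations. For every
$\eta>0$ there is an open set of smooth time independent dielectric media
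in which solutions lose at least $3|1/p-1/2|-\eta$ derivatives in $L^p$.
It contains analytic media and media arbitrarily close to the vacuum.
The exponent $3|1/p-1/2|$ is optimal. The loss is caused by chaotic rays
near a non-degenerate zero of the curl of the field of optic axes.
\end{abstract}

\maketitle

\section{Introduction}

Let $A_1,\ldots,A_n$ be real symmetric $m\times m$ matrix functions on
$\R^n$, let $B$ be a complex one, and suppose that they are bounded with
all derivatives. Put $P=\frac12\sum_j(A_jD_j+D_jA_j)+B$ and
$A(x,\xi)=\sum_jA_j(x)\xi_j$. The Cauchy problem
\begin{equation}\label{eq:cauchy}
iu'-Pu=0,\qquad u|_{t=0}=f,
\end{equation}
is solved by $u=U(t)f$, where $U(t)=e^{-itP}$. For $1<p<\infty$, let
$\alpha_p(P)$ be the infimum of those $\alpha\geq0$ for which there are
$T,C>0$ such that
\begin{equation}\label{eq:lp}
\sup_{0\leq t\leq T}\|U(t)f\|_{L^p}\leq C\|f\|_{L^p_\alpha},
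\qquad f\in C_0^\infty .
\end{equation}
Energy estimates and the finite speed of propagation always give
\begin{equation}\label{eq:trivial}
\alpha_p(P)\leq n|1/p-1/2|.
\end{equation}
For strictly hyperbolic systems Seeger, Sogge and Stein \cite{SSS} proved
the local estimate with $\alpha=(n-1)|1/p-1/2|$. The gain reflects the fact
that the fundamental solution is concentrated near a hypersurface.

However, multiple characteristics are often unavoidable. For $n=3$ and
$m\equiv2\pmod 4$ they are always present (Lax \cite{Lax}). Building on the
work of Rozenblum \cite{Roz}, Kamotski and Ruzhansky \cite{KR} extended the
estimate of \cite{SSS} to generic systems with smoothly diagonalizable
principal part. Triangular principal parts with smooth eigenvalues were
considered later in \cite{GJR} and \cite{RS}. These results do not cover
conical multiplicities, which are the typical ones for real symmetric
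systems and occur in crystal optics and elasticity. For them, parametrices
and normal forms are known in the involutive case (Melrose and Uhlmann
\cite{MU}) and under non-degeneracy conditions on Poisson brackets (Braam
and Duistermaat \cite{BD}, Colin de Verdi\`ere \cite{CdV}, Nolan and Uhlmann
\cite{NU}). Strichartz estimates for a class of biaxial media were obtained
by Schippa and Schnaubelt \cite{SS}.

It is thus natural to ask whether the loss $(n-1)|1/p-1/2|$ holds for the
systems of mathematical physics, or at least for generic ones. We will show
that it does not. For $n=3$ the elementary bound \eqref{eq:trivial} is the
best exponent valid for a dense set of systems, even if one considers only
Maxwell equations near the vacuum.

Let us describe our assumption. From now on $n=3$ and $x=(x',x_3)$.
We call $(x_0,\xi_0)$ a \emph{conical point} if $1$ is an eigenvalue of
$A(x_0,\xi_0)$ of multiplicity two, and the gap between the two nearby
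eigenvalues of $A(x_0,\xi)$ is comparable to the distance from $\xi$ to
$\R\xi_0$. Near such a point the corresponding block of $A$, in a smooth
real orthonormal frame, and its upper eigenvalue are
$$
\begin{pmatrix}1+\phi_3+\phi_1&\phi_2\\ \phi_2&1+\phi_3-\phi_1\end{pmatrix},
\qquad a=1+\phi_3+\sqrt{\phi_1^2+\phi_2^2},
$$
and $\partial_\xi\phi$ is invertible. Affine coordinates will be called
\emph{adapted} if $x_0=0$ and $\partial_\xi\phi(0,\xi_0)=I$ for some choice
of the frame. Then $\xi_0=(0,0,1)$ by homogeneity. The equation
$\phi(x,k(x))=0$ defines a smooth covector field $k(x)$ with $k(0)=\xi_0$.
In crystal optics this is the slowness vector along an optic axis.

\medskip\noindent
Condition D:\\
There is a conical point at which, in adapted coordinates,
$$\curl k(x)=Mx+O(|x|^2),\qquad \det M\neq0 .$$

\medskip
The matrix $M$ is necessarily traceless. The field $\curl k$ vanishes
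exactly where all brackets $\{\phi_i,\phi_j\}$ vanish on $\{\phi=0\}$. So
Condition D describes an isolated involutive point. It lies outside both
theories mentioned above, and it can not be removed by a small perturbation.

The idea of the proof is as follows. In self-similar variables, rays leaving
this point move like a massless charged particle in a plane, with a weak
dissipation. For a suitable $M$ the motion without dissipation has a
horseshoe of almost full dimension. We choose a horseshoe with zero mean
action, and then the dissipation does not drive rays away from it.
Consequently, the front issued from a nearby source is folded at every
scale. At wavelength $h$ it has almost $1/h$ essentially disjoint sheets of
thickness $h$. We send one wave back from each sheet and let these waves
focus at the source.

Several ingredients come from elsewhere. Large conservative horseshoes are
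due to Gorodetski \cite{Gor}, following Duarte \cite{Dua}. The description of
a slow drift of energy along a horseshoe by actions goes back to Gelfreich
and Turaev \cite{GT}, see also \cite{BG}. Propagation of Lagrangian states
along hyperbolic orbits beyond the Ehrenfest time is in the spirit of
\cite{An} and \cite{NZ}. Overlaps of the sheets are counted as in
C\'ordoba's Kakeya argument \cite{Cor}.

Throughout, $L^p_\alpha=(I-\Delta)^{-\alpha/2}L^p$, the $L^2$ norm is
$\|\cdot\|$, and $\Op_h$ is the semiclassical Weyl quantization. We use its
calculus as presented in \cite{Zw}. A \emph{ray} is a trajectory of the
Hamiltonian vector field $H_a$. A \emph{horseshoe} is a transitive, locally
maximal hyperbolic Cantor set.

\section{Main results}

\begin{theorem}\label{th:main}
For every $\eta>0$ there is a non-empty open cone $\mathcal M_\eta$ of
invertible matrices in the space of real traceless $3\times3$ matrices with
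the following property. If $P$ satisfies Condition D with
$M\in\mathcal M_\eta$, then
\begin{equation}\label{eq:main}
3|1/p-1/2|-\eta\leq\alpha_p(P)\leq3|1/p-1/2|,\qquad 1<p<\infty .
\end{equation}
This assumption is open with respect to the $C^2$ norm of $A_1,A_2,A_3$.
Every constant coefficient system with a conical point has compactly
supported perturbations, arbitrarily small in $C^\infty$, which satisfy it.
\end{theorem}

The lower bound is local and does not depend on $B$. Our main application is
to Maxwell equations
\begin{equation}\label{eq:maxwell}
\varepsilon(x)\partial_t\mathbf E=\curl\mathbf H,\quad
\partial_t\mathbf H=-\curl\mathbf E,\quad
\dv\varepsilon\mathbf E=\dv\mathbf H=0 .
\end{equation}
By a \emph{medium} we mean a real symmetric, uniformly positive definite
matrix function $\varepsilon(x)$, bounded with all derivatives. Its loss
$\alpha_p(\varepsilon)$ is defined by \eqref{eq:lp} for data satisfying the
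divergence conditions.

\begin{theorem}\label{th:maxwell}
For every $\eta>0$ there is a $C^2$-open set of media for which
$$\alpha_p(\varepsilon)\geq3|1/p-1/2|-\eta,\qquad 1<p<\infty .$$
This set contains real analytic media, it is dense among all media in the
uniform norm, and its $C^\infty$ closure contains all constant media.
Moreover, every constant medium has compactly supported perturbations,
arbitrarily small in $C^\infty$, with $\alpha_p(\varepsilon)=3|1/p-1/2|$ for
all $1<p<\infty$.
\end{theorem}

Thus for each $p\neq2$ and each $\alpha<3|1/p-1/2|$, estimate \eqref{eq:lp}
fails on an open set of media, however small $T$ is. We do not know whether
$\eta=0$ is possible on an open set. Here are further systems to which
Theorem \ref{th:main} applies.

\medskip\noindent
{\bf Example 1.} Let
$\Sigma(\xi')=\left(\begin{smallmatrix}\xi_1&\xi_2\\ \xi_2&-\xi_1
\end{smallmatrix}\right)$. The symbol $\xi_3I+\Sigma(\xi')$ has a conical
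point. So \eqref{eq:main} holds for an open set of $2\times2$ systems.

\medskip\noindent
{\bf Example 2.} Let $J$ be the rotation by $\pi/2$ and let $0<c<1$. The
symbol
$$\begin{pmatrix}\xi_3I+c\Sigma(\xi')&\xi_1I+\xi_2J\\
\xi_1I-\xi_2J&-\xi_3I\end{pmatrix}$$
is elliptic and has a conical point. Hence diagonalizability can not be
replaced by genericity in the $L^p$ theorem of \cite{KR}, even for elliptic
self-adjoint differential operators.

\medskip\noindent
{\bf Example 3.} Linear elasticity, written for velocity and stress, is a
real symmetric system, and a conical acoustic axis gives a conical point.
Rotating such a crystal and varying its density from point to point, one can
prescribe $k(x)$. So \eqref{eq:main} holds for an open set of elastic media.

\medskip
The geometric content of the paper is in the following theorem.

\begin{theorem}\label{th:rays}
For every $\delta>0$ there is a non-empty open set $\mathcal M$ of invertible
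traceless matrices with the following property. Let Condition D hold with
$M\in\mathcal M$ and let $0<T\leq1$. Then for arbitrarily large $N$, with
$\kappa=N^\delta$, there are $t_*\in(0,T]$, a smooth function $\beta$ with
$$\beta(0)=0,\qquad e^{\beta(t_*)}=N,\qquad 0\leq\dot\beta\leq\kappa,$$
and rays $\gamma_w:[0,t_*]\to\{a=1\}$, $w=1,\ldots,N$, lying in a given
neighbourhood of the conical point, such that:
\begin{itemize}
\item[(R1)] $|\phi_1|+|\phi_2|\geq1/\kappa$ on all $\gamma_w$.
\item[(R2)] The points $\gamma_w(0)$ lie on a curve of length at most one in
a single fibre $T^*_{x^0}\R^3$, and
$\max_t|\gamma_w(t)-\gamma_{w'}(t)|\geq1/\kappa$ for $w\neq w'$.
\item[(R3)] The linearized flow along $\gamma_w$ equals
$$S_t\diag(e^{\beta(t)},1,1,e^{-\beta(t)},1,1)S_0^{-1},$$
where $S_t=S_t^w$ are symplectic matrices, $\|S_t^{\pm1}\|\leq\kappa$, and
$S_0(\R^3\times0)=0\times\R^3$.
\item[(R4)] $|(\delta x,\delta\xi)|\leq\kappa|(\delta x',\delta\xi_3)|$ for
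all $(\delta x,\delta\xi)\in S_{t_*}(\R^3\times0)$.
\end{itemize}
\end{theorem}

Theorems \ref{th:main} and \ref{th:maxwell} are deduced from it in Sections
3 and 4. It is proved in Section 5, with the help of the results of
Section 6.

\section{Loss of regularity}

We take the rays of Theorem \ref{th:rays}, with $\delta$ small, and set
$$h=N^{-1}\kappa^{-R},$$
where $R$ is a large absolute constant to be chosen. We write
$X\lessapprox Y$ if $X\leq C'\kappa^CY$ for large $N$. Here, and in all
powers of $\kappa$ in Sections 3 and 4, \emph{$C$ is absolute and does not
depend on $\delta$ or $R$}. Multiplicative constants such as $C'$ may depend
on $P,\delta,R$, but not on $N$ or $w$. Let $\chi\in C_0^\infty(\R^3)$ be
real and equal to one for $|\xi|\leq3$.

\begin{prop}\label{prop:packets}
Let $R$ and $1/\delta$ exceed some absolute constant. For each $w$ there are
Schwartz functions $g_w,u_w$, a disc $B_w\subset\{|x'|\leq1\}$, and a
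function $\psi_w$ on $\R^2$ with
$|\partial^\alpha\psi_w|\leq C_\alpha\kappa^{C|\alpha|}$, with the following
properties. Put
$$T_w=\{x:\ x'\in B_w,\ |x_3-\psi_w(x')|\leq h_1\},\qquad h_1=\kappa^Ch .$$
\begin{itemize}
\item[(i)] $\|U(-t_*)g_w-u_w\|\lessapprox h$. The functions
$(1-\chi(hD))g_w$ and $(1-\chi(hD))u_w$ are $O(h^\infty)$ in $H^2$.
\item[(ii)] $|u_w(x^0)|\gtrapprox h^{-3/2}N^{-1/2}$.
\item[(iii)] $|g_w|\lessapprox h^{-1/2}$, and $g_w=O(h^\infty)$ in
$L^2(\R^3\setminus T_w)$.
\item[(iv)] Call $w,w'$ $\vartheta$-tangent if $|\psi_w-\psi_{w'}|\leq2h_1$
and $|\nabla\psi_w-\nabla\psi_{w'}|\leq\vartheta$ at some point of
$B_w\cap B_{w'}$. If $\vartheta\geq1/N$, then each $w$ is
$\vartheta$-tangent to $\lessapprox\vartheta N$ indices $w'$.
\end{itemize}
\end{prop}

This proposition is proved in Section 4.

\begin{proof}[Proof of Theorem \ref{th:main}]
We start with the upper bound. Decompose the data by a partition of unity
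subordinate to unit cubes, and use the finite speed of propagation. The $L^2$
estimate shows that $U(t)\chi(hD)$ has norm $O(h^{-3/2})$ on $L^1$. The $H^s$
estimate and Sobolev embedding show that it has norm $O(h^{-s})$ on
$L^\infty$ for $s>3/2$. Interpolation with $L^2$ and dyadic summation give
\eqref{eq:trivial}.

Now we prove the lower bound. By (ii) and (iv) there is a set $W$ of
$\gtrapprox N$ indices such that no two of them are $1/N$-tangent, and (ii)
holds for one and the same component of all $u_w$, $w\in W$, say the $j$-th.
For distinct $w,w'\in W$ we split $T_w\cap T_{w'}$ into $O(\log N)$ parts on
which $\vartheta/2<|\nabla\psi_w-\nabla\psi_{w'}|\leq\vartheta$, with dyadic
$\vartheta\geq2/N$. By Lemma \ref{l:sublevel} such a part has measure
$\lessapprox h^2/\vartheta$. By (iv), for a given $w$ it is non-empty for
$\lessapprox\vartheta N$ indices $w'$. Therefore
\begin{equation}\label{eq:overlap}
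\sum_{w\neq w'\in W}\meas(T_w\cap T_{w'})\lessapprox N^2h^2 .
\end{equation}
Choose numbers $c_w$ of modulus one so that the $j$-th components of
$c_wu_w(x^0)$ are positive. Write
$$\sum_{w\in W}c_w1_{T_w}g_w=G_1+G_2,$$
where $G_1$ is the restriction of the sum to the set of points lying in
exactly one slab. Since $l^2\leq2l(l-1)$ for $l\geq2$, (iii) and
\eqref{eq:overlap} give
$$|G_1|\lessapprox h^{-1/2},\qquad \|G_2\|\lessapprox Nh^{1/2}.$$
By (i) and (iii), $U(-t_*)\chi(hD)G_1$ differs from $\sum_Wc_wu_w$ by
$\lessapprox Nh^{1/2}$ in $L^2$. Let $f$ be $\chi(hD)\delta_{x^0}$ times the
$j$-th coordinate vector. As $\|f\|=O(h^{-3/2})$, we obtain
$$|(U(-t_*)\chi(hD)G_1,f)|\geq h^{-3/2}N^{1/2}
\big(c\kappa^{-C}-C'\kappa^C(Nh)^{1/2}\big).$$
We have $Nh=\kappa^{-R}$, and we now fix $R$ so that the first term
dominates. Put $g=\chi(hD)G_1/\|G_1\|_{L^\infty}$. Since
$\kappa\leq h^{-\delta}$, for $\delta$ small in terms of $\eta$ we get
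\begin{equation}\label{eq:pair}
|(U(-t_*)g,f)|\geq h^{-3/2+\eta}
\end{equation}
along a sequence $h\to0$, with $0<t_*\leq T$.

Let $p\geq2$ and $\alpha\geq0$. The support of $G_1$ lies in a fixed ball, so
$$\|g\|_{L^p_\alpha}=O(h^{-\alpha}),\qquad
\|f\|_{L^{p'}_\alpha}=O(h^{-\alpha-3/p}).$$
Now $U(-t)$ is the propagator of $-P$, and $U(-t)^*$ is the propagator of
$P^*$. Hence \eqref{eq:pair} shows that both $\alpha_p(-P)$ and
$\alpha_{p'}(P^*)$ are at least $3/2-3/p-\eta$.

The operator $P^*$ has the same principal symbol as $P$. If $A(x,\xi)$ is
replaced by $A(cx,\xi)$, then $M$ is replaced by $c^2M$. For $c=-1$ this is
the symbol of $-P$ in the coordinates $-x$. So we can apply the above result
to $-P$ and to $P^*$, which proves \eqref{eq:main} for $M\in\mathcal M$.
Dilations of $(t,x)$ extend it to the cone $\mathcal M_\eta$ generated by
$\mathcal M$.

A $C^2$-small change of $A_j$ causes a $C^2$-small change of $k$. As $M$ is
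invertible, the new field $\curl k$ has a nearby zero, with nearby adapted
coordinates and a nearby matrix. This proves openness. Finally, let
$A_0(\xi)$ have a conical point. Take a small $M\in\mathcal M_\eta$ and a
cut-off $\zeta$ equal to one near the origin, and put, in adapted
coordinates,
\begin{equation}\label{eq:k}
k(x)=\xi_0+\tfrac13\zeta(x)\,(Mx)\times x .
\end{equation}
Then $\curl k=Mx$ near $0$. Choose a matrix $G(x)$, depending smoothly on
$k(x)$ and equal to $I$ where $k=\xi_0$, such that $G(x)k(x)=\xi_0$. The
symbol $A_0(G(x)\xi)$ is the required perturbation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:maxwell}]
For $u=(\varepsilon^{1/2}\mathbf E,\mathbf H)$ the evolution equations in
\eqref{eq:maxwell} have the form \eqref{eq:cauchy}, and elements of the range
of $P$ satisfy the divergence conditions. The symbol $A$ has constant rank,
so there is a properly supported pseudo-differential operator $P^+$ of order
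$-1$ such that $P-P^2P^+$ has order zero. With $f_1=f-PP^+f$ we have
$$U(t)f=U(t)PP^+f+f_1-i\int_0^tU(s)Pf_1\,ds .$$
Thus \eqref{eq:lp} for data in $PC_0^\infty$ implies \eqref{eq:lp} for all
data, and $\alpha_p(\varepsilon)=\alpha_p(P)$.

The squares of the non-zero eigenvalues of $A$ are $|\xi|^2$ times the
eigenvalues of the quadratic form $\varepsilon^{-1}$ on $\xi^\perp$. Let
$\varepsilon_0$ be constant and biaxial, that is, with three distinct
eigenvalues. Then
$\varepsilon_0^{-1}v\cdot v=c|v|^2+2(\mathbf m\cdot v)(\mathbf n\cdot v)$,
where $\mathbf m,\mathbf n$ are independent and $|\mathbf n|=1$. For
$\zeta\perp\mathbf n$, this form equals
$c|v|^2-2(\mathbf m\cdot v)(\zeta\cdot v)$ on $(\mathbf n+\zeta)^\perp$. Its
eigenvalues there differ by
$2|\mathbf m\times\mathbf n||\zeta|+O(|\zeta|^2)$. So
$\xi_0=\mathbf n/\sqrt c$ gives a conical point.

Write the field \eqref{eq:k} in Euclidean coordinates as
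$k(x)=c(x)O(x)\xi_0$, where the scalar $c$ and the rotation $O$ depend
smoothly on $k$ and are trivial where $k=\xi_0$. The medium
$c^2O\varepsilon_0O^T$ satisfies the assumption of Theorem \ref{th:main}.
This perturbation can be made in any ball, and can be arbitrarily small in
$C^\infty$.

Any medium becomes constant and biaxial in a small ball after a uniformly
small, compactly supported change. For a constant medium this change can be
small in $C^\infty$. Convolution with a narrow Gaussian gives analytic media
in our open set. For the last statement, we make perturbations with
$\eta=1/l$, $l=1,2,\ldots$, in disjoint balls inside a ball where the medium
is constant and biaxial, taking them so small that their sum converges in
$C^\infty$.
\end{proof}

\section{Estimates for wave packets}

In this section we prove Proposition \ref{prop:packets}. We fix
$\gamma=\gamma_w$ and put
$$r=\kappa^{-8},\qquad \ell=\kappa^{-14},\qquad \hbar=h/\ell^2,\qquad
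\Phi_t(z)=\gamma(t)+\ell S_tz,$$
where $z=(y,\theta)\in\R^3\times\R^3$. We call $z$ the frame of $w$. For
$R\geq44$ we have $\hbar N\leq r^2$.

\subsection*{The model equation}
By (R1), the eigenvalue $a$ and a real unit eigenvector $e$ are smooth within
distance $c/\kappa$ of $\gamma(t)$, and their derivatives of order $l$ are
$O(\kappa^l)$. The sign of $e$ is fixed by continuity along $\gamma$. Let
$a^t$ be the second order Taylor polynomial of $a$ at $\gamma(t)$, and let
$a_1=e^TBe$. Take a real cut-off $\zeta(z)$ equal to one for $|z|\leq2$, and
set
$$p_t=\ell^{-2}\zeta\cdot(a-a^t)\circ\Phi_t,\qquad
q_t=\zeta\cdot\big(a_1\circ\Phi_t-a_1(\gamma(t))\big).$$
As $\ell^{-2}(\ell\kappa^2)^3=r$, both symbols are $O(r)$ with all
derivatives in $z$.

By (R3), in the ball $|z|\leq2$ rays are exactly the trajectories of the model
Hamiltonian $\dot\beta y_1\theta_1+p_t$. By Gronwall's inequality, any two
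model trajectories satisfy
\begin{equation}\label{eq:lip}
|z(t)-\tilde z(t)|\leq2e^{|\beta(t)-\beta(s)|}|z(s)-\tilde z(s)| .
\end{equation}
Let $d(s,t)=\diag(e^{\beta(s)-\beta(t)},1,1)$, which has norm one for
$s\leq t$. A model trajectory with $\theta(0)=0$ and $y(t)=y$ solves
\begin{align*}
y(s)&=d(s,t)y-\int_s^td(s,s')\,\partial_\theta p_{s'}(z(s'))\,ds',\\
\theta(s)&=-\int_0^sd(s',s)\,\partial_yp_{s'}(z(s'))\,ds' .
\end{align*}
The right hand side is a contraction in the uniform norm. So the solution
exists and is unique, and differentiating the equations we find that
\begin{equation}\label{eq:cross}
y(s)-d(s,t)y=O(r),\qquad\theta(s)=O(r),
\end{equation}
with all derivatives in $y$, uniformly for $0\leq s\leq t\leq t_*$. Hence the
model flow carries $\{\theta=0\}$ to a graph $\theta=\nabla\varphi_t(y)$,
where $\nabla\varphi_t=O(r)$ with all derivatives, $\nabla\varphi_t(0)=0$,
and
$$\partial_t\varphi+\dot\beta y_1\partial_{y_1}\varphi+
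p_t(y,\nabla\varphi)=0,\qquad\varphi_0=0 .$$
Let
$$\mathcal Q=D_t+\tfrac12\dot\beta(y_1D_1+D_1y_1)
+\hbar^{-1}\Op_\hbar(p_t)+\Op_\hbar(q_t).$$
We define $v(t)$ for $0\leq t\leq t_*$ by
$$\mathcal Qv=0,\qquad v(t_*)=r^{-3/2}\chi_0(y/r)e^{i\varphi_{t_*}/\hbar},$$
where $\chi_0\geq0$ is a non-zero smooth function supported in the unit ball.

\begin{lemma}\label{l:local}
For $0\leq t\leq t_*$ we have
$\|y^\alpha v(t)\|+\|(\hbar D)^\alpha v(t)\|\leq C_\alpha r^{|\alpha|}$.
\end{lemma}

\begin{proof}
For $\alpha=0$ this is the energy estimate. Let us commute $y^\alpha$ with
$\mathcal Q$. The dilation term contributes
$\alpha_1\dot\beta\|y^\alpha v\|\geq0$ to $\frac{d}{dt}\|y^\alpha v\|$, which
is the favourable sign for the backward problem. The other terms are of the
form $K_{\alpha'}y^{\alpha'}v$ with $\alpha'<\alpha$ and
$\|K_{\alpha'}\|=O(r\hbar^{|\alpha-\alpha'|-1})$. The first bound follows by
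induction.

The function $c=e^{-i\varphi/\hbar}v$ solves an equation of the same form, in
which $p_t$ is replaced by
$\tilde p=p_t(y,\nabla\varphi+\theta)-p_t(y,\nabla\varphi)$, and $q_t$ by
another symbol with uniformly bounded derivatives. All
$\partial_y^\alpha\tilde p$ vanish at $\theta=0$, so the operators
$\hbar^{-1}\Op_\hbar(\partial_y^\alpha\tilde p)$ are uniformly bounded from
$H^1$ to $L^2$. Commuting with $D^\alpha$, we get
$$-\tfrac{d}{dt}\|c\|_{H^l}\leq(l\dot\beta+C_l)\|c\|_{H^l}.$$
Thus $\|c(t)\|_{H^l}\leq C_l(N/r)^l\leq C_l(r/\hbar)^l$. Since
$\nabla\varphi=O(r)$ with all derivatives, this gives the second bound.
\end{proof}

As $r$ is a positive power of $h$, Lemma \ref{l:local} shows that $v(t)$ is
microlocalized in $|z|\leq1$, modulo $O(h^\infty)$ in the Schwartz space.
It also gives $\|v(t)\|_{L^1}=O(1)$.

\subsection*{Proof of (i)}
Let $\mathcal U_0$ be a unitary operator, composed of a dilation, a
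metaplectic operator and a phase space translation, for which
\begin{equation}\label{eq:egorov}
\mathcal U_t^*\Op_h(f)\,\mathcal U_t=\Op_\hbar(f\circ\Phi_t)
\end{equation}
holds at $t=0$ for all symbols $f$. Define $\mathcal U_t$ by
$$(D_t+h^{-1}\Op_h(a^t))\,\mathcal U_t=
\mathcal U_t\big(D_t+\tfrac12\dot\beta(y_1D_1+D_1y_1)\big).$$
Both Hamiltonians are quadratic, so by (R3) formula \eqref{eq:egorov} holds
for all $t$. The function
$\tilde v=\exp(-i\int_0^ta_1(\gamma)\,ds)\,\mathcal U_tv$ solves
$(hD_t+\Op_h(\tilde a_t))\tilde v=0$, with $\tilde a_t=a+ha_1$ on
$\Phi_t(\{|z|\leq2\})$.

Since $e$ is a real unit vector, $e^T\{a,e\}=0$. Since
$e^T\partial(A-a)=-(\partial e)^T(A-a)$ and $A$ is symmetric, we also have
$e^T\{A-a,e\}=0$. Therefore the equation
$$(A-a)e_1=a_1e-Be-\tfrac1{2i}\{A+a,e\}$$
has a solution $e_1\perp e$, whose derivatives of order $l$ are
$O(\kappa^{l+2})$. Put
$$\mathbf e_t=(\zeta\circ\Phi_t^{-1})(e+he_1),\qquad
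u(t)=\Op_h(\mathbf e_t)\tilde v(t).$$
As $hP=\Op_h(A+hB)$, we have
$$h(D_t+P)u=\Op_h\big(hD_t\mathbf e_t+(A+hB)\#\mathbf e_t
-\mathbf e_t\#\tilde a_t\big)\tilde v .$$
The terms of order $h^0$ and $h^1$ in this symbol vanish on
$\Phi_t(\{|z|\leq2\})$, so they contribute $O(h^\infty)$. The remainder has
operator norm $\lessapprox h^2$. Hence $\|(D_t+P)u\|\lessapprox h$. We set
$g_w=u(t_*)$ and $u_w=u(0)$. Now (i) follows from the energy estimate and the
microlocalization of $v$.

\subsection*{Proof of (ii)}
By (R3), the components of $(x-x^0)\circ\Phi_0$ are independent linear forms
in $\theta$. So $\mathcal U_0^*\delta_{x^0}$ is a constant function $c_0$.
Computing $(f(hD)\delta_{x^0},\delta_{x^0})$ by means of \eqref{eq:egorov},
we find
$$|c_0|^2=(2\pi h)^{-3}|\det\partial_y(\xi\circ\Phi_0)|\gtrapprox h^{-3}.$$
Choose $j$ with $|e_j(\gamma(0))|\geq m^{-1/2}$, where the subscript $j$
now denotes a component. The $j$-th component of $u_w(x^0)$ equals
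$\bar c_0\,(v(0),c_0^\sharp)$, where
$c_0^\sharp=\Op_\hbar(\mathbf e_{0,j}\circ\Phi_0)^*1$. The function
$c^\sharp_0$ has uniformly bounded derivatives and equals
$e_j(\gamma(0))+o(1)$ for $|y|\leq1$.

Let $Y=\partial_\theta p_t(y,\nabla\varphi)$, and solve the transport equation
$$\partial_tc^\sharp+(\dot\beta y_1\partial_{y_1}+Y\cdot\nabla)c^\sharp
+\big(\tfrac12\dv Y+i\bar q_t(y,\nabla\varphi)\big)c^\sharp=0$$
with initial value $c^\sharp_0$. By \eqref{eq:cross}, $c^\sharp$ has
uniformly bounded derivatives in $y$, and
$c^\sharp(t_*,y)=e_j(\gamma(0))+o(1)$ for $|y|\leq r$. The function
$v^\sharp=e^{-\beta/2}c^\sharp e^{i\varphi/\hbar}$ satisfies
$\mathcal Q^*v^\sharp=O(\hbar)$ in $L^\infty$. Consequently,
$$|(v(0),c_0^\sharp)|=|(v(t_*),v^\sharp(t_*))|+O(\hbar)
\geq cN^{-1/2}r^{3/2},$$
because $\hbar\leq r^2/N$. This proves (ii).

\subsection*{Proof of (iii)}
Let
$\mathcal L_w=\{\Phi_{t_*}(y,\nabla\varphi_{t_*}(y)):|y|<1\}$. By
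\eqref{eq:cross} this is an open piece of the image of $T^*_{x^0}\R^3$ under
the flow of $H_a$. So it is Lagrangian and tangent to the radial vector
field. By (R4), on $\mathcal L_w$ we have
\begin{equation}\label{eq:proj}
(x',\xi_3)=(x',\xi_3)|_{\gamma(t_*)}+\ell\,G\big(y+O(\kappa^3r)\big),
\end{equation}
where $G$ is linear, $\|G\|\leq\kappa$, $\|G^{-1}\|\leq\kappa^2$, and the
error vanishes at $y=0$ and has the same bound with all derivatives.
Thus $\mathcal L_w$ is a graph over the ball of radius $\ell\kappa^{-2}/2$ in
the variables $(x',\xi_3)$. Being conic and Lagrangian, it is given there by
$$x_3=\psi_w(x'),\qquad\xi'=-\xi_3\nabla\psi_w(x'),\qquad
|\partial^\alpha\psi_w|\leq C_\alpha\kappa^{C|\alpha|}.$$
We extend $\psi_w$ to $\R^2$ by a cut-off. Let $B_w$ be the concentric disc of
radius $\ell\kappa^{-6}$. The part $|y|\leq r$ of $\mathcal L_w$ lies over
the disc of half this radius.

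Modulo $O(h^\infty)$ we have
$g_w=\mathcal U_{t_*}(ce^{i\varphi_{t_*}/\hbar})$, where $c$ is supported in
$|y|\leq r$ and
$|\partial^\alpha c|\leq C_\alpha r^{-3/2}\kappa^{C|\alpha|}$. Consider the
operators
$$Y_0=h^{-1}(x_3-\psi_w),\quad Y_j=D_j+(\partial_j\psi_w)D_3\ \ (j=1,2),
\quad Y_3=hD_3 .$$
The symbols of $hY_0,hY_1,hY_2$ vanish on $\mathcal L_w$ over the support of
$c$. We use \eqref{eq:egorov} and the expansion for the action of a
pseudo-differential operator on $ce^{i\varphi/\hbar}$. It shows that each
$Y_j$ preserves the form of $g_w$ and multiplies the bounds for the amplitude
by at most $\kappa^{C_0}$, with $C_0$ absolute. Hence
$$\|Y_{j_1}\cdots Y_{j_l}g_w\|\leq C_l\kappa^{C_0l}.$$
In the variables $x'$ and $s=(x_3-\psi_w)/h$ these operators are $s$,
$D_{x_1}$, $D_{x_2}$ and $D_s$. So Sobolev embedding gives
$|g_w|\lessapprox h^{-1/2}$. High powers of $Y_0$ show that $g_w$ is
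$O(h^\infty)$ in $L^2$ where $|s|>\kappa^{C_0+1}$. The support of $c$ shows
the same where $x'\notin B_w$. This is (iii), with $h_1=\kappa^{C_0+1}h$.

\subsection*{Proof of (iv)}
We take $R\geq C_0+1$, so that $h_1\leq1/N\leq\vartheta$. If $x'\in B_w$, the
point of $\mathcal L_w$ over $x'$ with the same $\xi_3$ as $\gamma(t_*)$ has
$|y|\leq2\kappa^{-4}$, and there $a=1+O(\ell\kappa^{-3})$. By
\eqref{eq:proj}, its dilate lying on $\{a=1\}$ has $|y|=O(1/\kappa)$. By
\eqref{eq:cross}, the ray ending at this dilate stays in $|z|\leq1/2$ in the
frame of $w$.

Let $w'$ be $\vartheta$-tangent to $w$ at $x'$. Since $a$ is Lipschitz, the
two points of $\{a=1\}$ obtained in this way for $w$ and $w'$ are
$O(\vartheta)$ apart. In the frame of $w$ their distance is
$O(\kappa\vartheta/\ell)$. Define $t_1$ by
$e^{\beta(t_1)}=\kappa^2\vartheta N/\ell$; if this number exceeds $N$ there is
nothing to prove. By \eqref{eq:lip}, on $[t_1,t_*]$ both rays stay in
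$|z|\leq1$ in the frame of $w$. Therefore
$|\gamma_w-\gamma_{w'}|\leq2\ell\kappa$ on $[t_1,t_*]$.

If $w''\neq w'$ is also $\vartheta$-tangent to $w$, it follows that the
separation of $\gamma_{w'}$ and $\gamma_{w''}$ required by (R2) occurs before
$t_1$. Applying \eqref{eq:lip} in the frame of $w'$, we get
$|\gamma_{w'}(0)-\gamma_{w''}(0)|\geq\ell e^{-\beta(t_1)}/(2\kappa)$. The
initial points lie on a curve of length at most one, so the number of such
indices is $\lessapprox\vartheta N$. Proposition \ref{prop:packets} is
proved.

\section{Construction of rays}

In this section we prove Theorem \ref{th:rays}. For $X,\Xi\in\R^2$ and
$X^\perp=(-X_2,X_1)$, consider the Hamiltonian
\begin{equation}\label{eq:H}
\begin{gathered}
H(X,\Xi)=|\Xi-K(X)|+V(X),\\
K=(1+\mu bX_1)X^\perp,\qquad V=-\tfrac12|X|^2+2\mu X_1X_2,
\end{gathered}
\end{equation}
with real parameters $\mu,b$. Its time will be denoted by $\sigma$. If $F_E$
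is a return map to a section of $\{H=E\}$, with return time $\tau_E$, we put
\begin{equation}\label{eq:g}
g_E=\int_0^{\tau_E}(X\cdot H_X+2\Xi\cdot H_\Xi)\,d\sigma
=3\int_0^{\tau_E}\Xi\cdot\dot X\,d\sigma-X\cdot\Xi\Big|_0^{\tau_E}.
\end{equation}
The following proposition is proved in Section 6.

\begin{prop}\label{prop:horse}
For every $\delta>0$ there are $|\mu|<1/4$, $b$, numbers
$\lambda,\bar\tau>0$, a compact interval $\mathcal I$ with interior points
$E_1<E_2$, and a smooth family of return maps $F_E$, $E\in\mathcal I$, with a
continuous family of conjugate horseshoes $\Lambda_E=\iota_E(\Lambda)$, whose
trajectories avoid $\{\Xi=K(X)\}$, such that:
\begin{itemize}
\item[(i)] The topological entropy of $\Lambda$ is at least
$(1-\delta)\lambda\bar\tau$. For all invariant probability measures on all
$\Lambda_E$, the mean of $\tau_E$ and the positive Lyapunov exponent of $F_E$
are within a factor $1\pm\delta$ of $\bar\tau$ and $\lambda\bar\tau$,
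respectively.
\item[(ii)] For all invariant probability measures on $\Lambda_E$, the mean
of $g_E$ is negative if $E=E_1$ and positive if $E=E_2$.
\end{itemize}
\end{prop}

Let $\Omega$ be the compact union of the trajectories of $H$ through all
$\Lambda_E$. Since $\delta$ is arbitrary, it is enough to prove Theorem
\ref{th:rays} with $\kappa=N^{C\delta}$, where $C$ is absolute. Below we
choose, in this order, a system of cones, a source, a distance $d$, a rate
$\nu$, the set $\mathcal M$, and a length $s$.

\subsection*{Self-similar variables}
For $\nu>0$ let
$$k_\nu(x)=\big((\nu x_3+\mu bx_1)x'^\perp,\,-V(x')\big),\qquad
\curl k_\nu=M_\nu x .$$
Then $\det M_\nu=2\nu(\nu^2+1-4\mu^2)\neq0$. Under Condition D there is a
cubic polynomial $f$ such that $k-\nabla f-k_\nu$ equals
$\frac13((M-M_\nu)x)\times x$ plus a function vanishing to third order at the
origin. For $x_3>0$ we substitute
$$x_3=e^{\nu\sigma},\quad\rho=\nu x_3,\quad x'=\rho X,\quad
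\xi-\nabla f(x)=\rho^2(\Xi,-\mathcal H).$$
In adapted coordinates $\phi=(I+O(|x|+|\xi-k|))(\xi-k)$. Therefore
$$\rho^{-2}\phi=(\Xi-K,\ V-\mathcal H)+O_\nu(|M-M_\nu|+x_3)$$
in $C^2$, on bounded sets of $(X,\Xi,\mathcal H)$. Hence there is a
neighbourhood $\mathcal M$ of $M_\nu$ with the following property. If
$M\in\mathcal M$ and $s\leq T/2$ is small, then for $x_3\leq5s$ and
$(X,\Xi)$ near $\Omega$, the equation $a=1$ reads $\mathcal H=H+O(\nu^2)$,
with error in $C^2(X,\Xi)$.

Rays parametrized by $x_3$ are the trajectories of $\rho^2\mathcal H$ in the
canonical variables $(\rho X,\rho^2\Xi)$. Since $dx_3=\rho\,d\sigma$, they
satisfy
\begin{equation}\label{eq:slow}
\dot X=H_\Xi-\nu X+O(\nu^2),\qquad\dot\Xi=-H_X-2\nu\Xi+O(\nu^2),
\end{equation}
with errors in $C^1$. We extend this system to all $\sigma$ by freezing the
errors for $x_3\geq5s$. For $x_3\leq5s$, along these rays we have
$1/2\leq dx_3/dt\leq2$ and $|\phi_1|+|\phi_2|\geq c\rho^2$.

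\subsection*{Cones and the source}
Over $\Omega$ the linearized flow of $H$ has a continuous invariant splitting
$E^u\oplus E^c\oplus E^s$. Here $E^u,E^s$ are the strong unstable and stable
lines, and the plane $E^c$ is their symplectic complement. It contains the
vector field of $H$, and its area is preserved, so vectors of $E^c$ grow at
most linearly. By Proposition \ref{prop:horse}(i) there is a large $T_0$ such
that the time $T_0$ map multiplies lengths in $E^u$, $E^c$, $E^s$ by
\begin{equation}\label{eq:rates}
e^{(1+O(\delta))\lambda T_0},\qquad e^{O(\delta)\lambda T_0},\qquad
e^{(-1+O(\delta))\lambda T_0}.
\end{equation}
We fix cones around the three subbundles, defined near $\Omega$, so narrow
that \eqref{eq:rates} holds in them. We also make the unstable and stable
cones so narrow that the symplectic complement of two vectors, one from each,
lies in the central cone. The unstable cone is strictly invariant forwards
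and the stable one backwards. All this remains true for time $T_0$ maps of
\eqref{eq:slow} along trajectories close to $\Omega$, if $\nu$ is small.

Fix $E_0\in(E_1,E_2)$. By Lemma \ref{l:vertical}(b) there is a point
$(X^0,\Xi^0)\in\Omega$ with $H=E_0$ at which the tangent to the circle
$\{X=X^0,\ H=E_0\}$ has a non-zero $E^u$ component. After a fixed number of
returns this tangent is well inside the unstable cone. Moreover, a short arc
$\Gamma$ of the circle becomes a curve in the section which passes through a
point $\iota_{E_0}(z^0)$ and is almost tangent to the unstable direction. We
count returns from that moment.

\subsection*{Shadowing}
We claim that the following holds for small $d$, for $\nu$ small in terms of
$d$, and for any initial time $\sigma_0$. If $(z_j)_{j\geq0}$ is an orbit in
$\Lambda$ with $z_0$ close enough to $z^0$, then there is a solution of
\eqref{eq:slow}, starting on $\Gamma$ at time $\sigma_0$, whose $j$-th return
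has energy $E^{(j)}\in\mathcal I$ and lies within $O(d)$ of
$\iota_{E^{(j)}}(z_j)$, for all $j$.

For a point $z$ of the section with energy $E$, let $p_j,q_j$ be the unstable
and stable components of $z-\iota_E(z_j)$ in an adapted norm. If
$|p_j|,|q_j|\leq d$, then by \eqref{eq:g} and \eqref{eq:slow} the next return
satisfies
\begin{gather*}
p_{j+1}=\lambda^u_jp_j+O(d^2)+o(1),\qquad
q_{j+1}=\lambda^s_jq_j+O(d^2)+o(1),\\
E^{(j+1)}=E^{(j)}-\nu g_{E^{(j)}}(z)+O(\nu^2).
\end{gather*}
Here $|\lambda^u_j|$ and $1/|\lambda^s_j|$ exceed a constant greater than one,
and $o(1)$ tends to zero with $\nu$, uniformly in everything else. Consider
an arc on which $|p_j|,|q_j|\leq d$ and $p_j$ takes the values $\pm d$ at the
ends. Its image contains a subarc with the same properties for $j+1$. The arc
$\Gamma$ provides such an arc for $j=0$.

It remains to control the energy. By Proposition \ref{prop:horse}(ii) and
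compactness there is $n_0$ such that every sum of $g_{E_2}$ over $n_0$
consecutive points of an orbit in $\Lambda_{E_2}$ is at least one. So for
small $d$ and $\nu$ we have $E^{(j+n_0)}<E^{(j)}$ whenever
$E^{(j)}=E_2+O(\nu)$. In any case the energy changes by $O(\nu)$ during $n_0$
returns. By induction $E^{(j)}\leq E_2+O(\nu)$, and similarly
$E^{(j)}\geq E_1-O(\nu)$. Thus the construction of arcs continues for all $j$,
and a common point of the nested subarcs of $\Gamma$ proves the claim.

\subsection*{Proof of (R1) and (R2)}
We also require $\nu\leq\delta\lambda$. Put $x_3^0=e^{\nu\sigma_0}$ and
$\Theta=\nu^{-1}\log(s/x_3^0)$, and let $\sigma_0\to-\infty$. The solutions
just constructed are rays from a single point $x^0$, and their initial
covectors lie on a short curve. We follow them for $0\leq t\leq2s$. On them
$x_3$ is comparable to $x_3^0+t$, and $\rho\geq ce^{-\delta\lambda\Theta}$.
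Before $t=s$ each of them makes at least $J=(1-O(\delta))\Theta/\bar\tau$
returns.

Let $d_0$ be an expansivity constant of $\Lambda$; we take $d\ll d_0$. By
transitivity and Proposition \ref{prop:horse}(i), there are
$e^{(1+O(\delta))\lambda\Theta}$ orbits starting close to $z^0$, any two of
which are $d_0$ apart at some step $j\leq J$. We take the corresponding rays.
Later we will keep a fixed proportion of them. Their number $N$ then satisfies
$\log N=(1+O(\delta))\lambda\Theta$, and $\rho^{-1}\leq N^{O(\delta)}$. This
gives (R1).

Suppose that two of the rays stay within $1/\kappa$ of each other for
$t\leq s$, where $\kappa\geq\max\rho^{-3}$. Then their coordinates
$(X,\Xi,\sigma)$ differ by $o(1)$ as $\sigma_0\to-\infty$. By transversality
to the section and induction on $j$, their $j$-th returns differ by $o(1)$,
uniformly for $j\leq J$. This contradicts the choice of the orbits, so (R2)
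holds for any $t_*\geq s$.

\subsection*{Proof of (R3)}
We call a variation vertical if $\delta X=0$. The linearization of
\eqref{eq:slow} preserves the form
$\omega=d\xi'\wedge dx'=\rho^3d\Xi\wedge dX$. Let $v_1$ be its solution which
is a unit tangent to $\Gamma$ at $\sigma_0$. Let $v_1'$ be a solution lying
in the stable cone at the end of the ray, with $\omega(v_1',v_1)=1$. Their
symplectic complement is invariant. At $\sigma_0$ it contains a vertical unit
vector $v_2$, because the vertical plane is Lagrangian and contains $v_1$.
We complete $v_2$ to a symplectic basis $v_2,v_2'$ of this complement, with
$v_2'$ orthogonal to $v_2$ at $\sigma_0$. The properties of the cones give
\begin{gather*}
|v_1|\leq N^{O(\delta)}e^{\lambda(\sigma-\sigma_0)},\qquad
|v_1'|\leq N^{O(\delta)}e^{-\lambda(\sigma-\sigma_0)},\\
|v_2|+|v_2'|\leq N^{O(\delta)}.
\end{gather*}
The same bounds hold in the variables $(x',\xi')$.

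Regard each of these variations as a vector $\hat v$ tangent to
$\{a=1,\ x_3={\rm const}\}$, and put
$\tilde v=\hat v-\langle\xi\,dx,\hat v\rangle H_a$. The flow of $H_a$
preserves $\xi\,dx$, and $\langle\xi\,dx,H_a\rangle=1$. So $\tilde v$ solves
the linearized equation of $H_a$. The map $v\mapsto\tilde v$ is bounded and
symplectic, and its range is the symplectic complement of the two bounded
solutions $\xi\partial_\xi$ and $H_a$.

Given $t_*\in[s,2s]$, put $\beta(t)=c\log(1+t/x_3^0)$, where $c$ is defined by
$e^{\beta(t_*)}=N$. Then $\beta=\lambda(\sigma-\sigma_0)+O(\delta)\log N$ on
every ray, and $0\leq\dot\beta\leq N^{O(\delta)}$. The matrix $S_t$ with
columns
$$e^{-\beta}\tilde v_1,\quad\tilde v_2,\quad\xi\partial_\xi,\quad
e^{\beta}\tilde v_1',\quad\tilde v_2',\quad-H_a$$
satisfies (R3).

\subsection*{Proof of (R4)}
By Lemma \ref{l:vertical}(a) and compactness there is $c>0$ with the following
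property. Every Lagrangian plane, transported along a trajectory in $\Omega$
for unit time, makes an angle at least $c$ with the vertical plane during a
time interval of length $c$. For small $d$ and $\nu$ the same holds along our
rays, with a smaller $c$.

Apply this to the plane spanned by $v_1,v_2$. Each ray has a set of good times
$t\in[s,2s]$ whose measure is bounded below independently of $\sigma_0$. Hence
some $t_*\in[s,2s]$ is good for a fixed proportion of the rays, and we keep
these. At time $t_*$ all vectors $v$ of this plane satisfy
$|v|\leq C|\delta x'|$, with $C$ independent of $\sigma_0$. The $x'$ component
of $\tilde v$ is $\delta x'-(\xi'\cdot\delta x')\partial_{\xi'}a$, which is
comparable to $\delta x'$ because $\xi'$ is small. The vector
$\xi\partial_\xi$ has $\delta x'=0$ and $\delta\xi_3$ close to one. This gives
(R4) and completes the proof of Theorem \ref{th:rays}.

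\section{Auxiliary results}

To prove Proposition \ref{prop:horse} we use three known facts about area
preserving surface maps.

\medskip\noindent
(F1) For suitable $c$, the H\'enon maps $(x,y)\mapsto(y,c-x-y^2)$ have
horseshoes of Hausdorff dimension arbitrarily close to two (Gorodetski
\cite{Gor}). By the dimension formula of McCluskey and Manning \cite{MM},
these carry ergodic measures for which the ratio of the entropy to the
positive Lyapunov exponent is arbitrarily close to one.

\medskip\noindent
(F2) Let a smooth family of symplectic planar maps, with finitely many
parameters, unfold transversally a quadratic homoclinic tangency of a saddle.
Let $T_0$ be the map near the saddle and $T_1$ the map along the homoclinic
excursion. After rescaling the coordinates and the splitting parameter,
$T_1T_0^n$ converges to the H\'enon family as $n\to\infty$, in $C^1$ on
bounded sets of $(x,y,c)$ and uniformly in the remaining parameters
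(\cite{MR}, \cite[Section 4]{DGG}).

\medskip\noindent
(F3) Let $\mathfrak m$ be an ergodic measure of positive entropy on a
horseshoe. Then there are sub-horseshoes with entropy arbitrarily close to
that of $\mathfrak m$, all of whose invariant probability measures lie in a
given weak neighbourhood of $\mathfrak m$ (Katok \cite{Ka}, in the form given
in \cite{ACW}).

\begin{proof}[Proof of Proposition \ref{prop:horse}]
First we find a homoclinic tangency. Where $E>V$, trajectories on $\{H=E\}$
are, after the change of time $d\sigma=(E-V)d\tau$, the trajectories of
$$G=\tfrac12|\Xi-K|^2-\tfrac12(E-V)^2$$
on $\{G=0\}$. For $\mu=0$ the angular momentum $L=\Xi\cdot X^\perp$ is
conserved. If also $E=1/2$, then
$$G=\tfrac12|\Xi|^2-\tfrac18(1-|X|^2)^2-L .$$
Identify $\R^2$ with $\mathbb C$. This system has the hyperbolic periodic
orbit $\mathcal O$ given by $X=e^{-i\tau}$, $\Xi=0$, and a circle of
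homoclinic orbits
$$X=re^{i(\varphi-\tau)},\qquad r=\tanh(\tau/2),\qquad L=0 .$$
On all of them $|\Xi-K|=E-V\geq1/2$. For nearby $E$ and small $\mu$, the
stable and unstable manifolds of $\mathcal O$ cross the outgoing section
$|X|=1/2$ along graphs $L=L^s(\varphi)$ and $L=L^u(\varphi)$. These coincide
for $\mu=0$, so $\mathcal D=(L^s-L^u)/\mu$ is smooth in $(\varphi,b,E,\mu)$.

The derivative $dL/d\tau$ is minus the derivative of $G$ along rotations. We
integrate it in the sense of Abel along the stable and unstable half-orbits.
The contributions from infinity cancel, since both equal the mean of $L$ over
$\mathcal O$. At $\mu=0$, $E=1/2$ this gives Melnikov's formula
$$\mathcal D=\frac{\partial}{\partial\varphi}\int_\R\partial_\mu G\,d\tau,$$
where, on the homoclinic orbit,
$$\partial_\mu G=br^3\cos(\varphi-\tau)+\tfrac12(r^2+r^4)\sin2(\varphi-\tau).$$
Let $J_l(j)=\int r^le^{-ij\tau}d\tau$ for $j\neq0$, in the sense of Abel. Then
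$J_0=0$ and $J_1=-2\pi i/\sinh\pi j$. The equation $r'=(1-r^2)/2$ gives
$J_{l+1}=J_{l-1}-(2ij/l)J_l$. Hence
$$J_3(1)=\frac{2\pi i}{\sinh\pi}=:ic_1,\qquad
J_2(2)+J_4(2)=\frac{8\pi}{3\sinh2\pi}=:c_2,$$
and therefore
$$\mathcal D=c_2\cos2\varphi-c_1b\cos\varphi .$$
At $\varphi=0$, $b=c_2/c_1$ we have $\mathcal D=\mathcal D_\varphi=0$,
$\mathcal D_{\varphi\varphi}=-3c_2$ and $\mathcal D_b=-c_1$. By the implicit
function theorem, for small $\mu\neq0$ and $E$ near $1/2$ there is a quadratic
homoclinic tangency at $b=b(E,\mu)$, which is unfolded transversally by $b$.

Next we make the mean action vanish. Recall that for a family of periodic
orbits of a fixed Hamiltonian, the derivative of the action
$\oint\Xi\cdot dX$ with respect to the energy is the period. For $\mu=0$ the
action $I$ of $\mathcal O$ does not depend on $b$ and has a simple zero at
$E=1/2$. So we can fix a small $\mu\neq0$, and a short interval $[E_-,E_+]$
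on which (F2) applies, such that along the curve $b=b(E,\mu)$ we have
$I(E_-)<0<I(E_+)$.

By (F1), choose a H\'enon map, a horseshoe and an ergodic measure
$\mathfrak m$ for which the ratio of entropy to exponent exceeds
$1-\delta/4$. By (F2), for large $n$ there is a continuous curve $b=b_n(E)$,
close to $b(E,\mu)$, along which the rescaled return map $T_1T_0^n$ is
$C^1$-close to this H\'enon map. The horseshoe and the measure $\mathfrak m$
continue along this curve, with ratio greater than $1-\delta/2$.

During one return a trajectory makes $n$ turns near $\mathcal O$, and the sum
of its distances from $\mathcal O$ over these turns is bounded. So
\eqref{eq:g} gives $g_E=3nI+O(1)$. We fix $n$ so large that
$\int g_E\,d\mathfrak m$ has opposite signs at the ends of the curve. It then
vanishes at some $E_*$, and we fix $b=b_n(E_*)$.

Now let $E$ vary in a short interval $\mathcal I$ around $E_*$, with $b$
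fixed, and continue the horseshoe. Define $\bar\tau$ and $\lambda\bar\tau$ as
the mean return time and the exponent of $\mathfrak m$ at $E_*$. For measures
carried by periodic orbits, \eqref{eq:g} and the formula for the derivative of
the action give
$$\int g_E-\int g_{E_*}=3\int_{E_*}^E\Big(\int\tau_{E'}\Big)dE' .$$
Such measures are dense among invariant measures of a horseshoe, so this
identity holds for $\mathfrak m$. Thus $\int g_E\,d\mathfrak m$ has the sign
of $E-E_*$. We take $\mathcal I$ so short that the mean return time and the
exponent of $\mathfrak m$ vary within a factor $1\pm\delta/2$, and choose
interior points $E_1<E_*<E_2$. The functions $\tau_E$, $g_E$ and the
logarithms of the unstable Jacobians, pulled back by the conjugacies, form a
compact family of continuous functions. So (F3) gives a sub-horseshoe
$\Lambda$ satisfying (i) and (ii).
\end{proof}

\begin{lemma}\label{l:vertical}
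Consider a trajectory of $H$ in $\Omega$, and let $\mathbf u=\dot X$.
\begin{itemize}
\item[(a)] A Lagrangian plane transported by the linearized flow can not meet
the vertical plane non-trivially at all times of an interval.
\item[(b)] At some time the vector $(0,\mathbf u^\perp)$ has a non-zero $E^u$
component.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Pi=\Xi-K$. Then $\mathbf u=\Pi/|\Pi|$, and by Hamilton's equations
$\dot\Pi$ is a function of $X$ and $\mathbf u$ only. Suppose that a non-zero
solution of the linearized system has $\delta X=0$ on an interval. Then
$\delta\mathbf u=0$, so $\delta\Pi$ is constant and parallel to $\mathbf u$.
Thus $\mathbf u$ is constant on this interval and, by analyticity, on the
whole trajectory. This is impossible since the trajectory is bounded. So
there are no vertical solutions.

Suppose that (a) fails. On a smaller interval the intersection has constant
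dimension. Let $(0,\pi(\sigma))$ be a smooth section of it. Since the plane is
transported by the flow, it also contains
$(-H_{\Xi\Xi}\pi,\ \dot\pi+H_{X\Xi}\pi)$. Since it is Lagrangian,
$\pi\cdot H_{\Xi\Xi}\pi=0$. Hence $\pi$ is parallel to $\mathbf u$ and
$H_{\Xi\Xi}\pi=0$. So the intersection is a line, and $\dot\pi+H_{X\Xi}\pi$ is
a multiple of $\pi$. Multiplying $\pi$ by a scalar function we get a vertical
solution, a contradiction.

Suppose that (b) fails. Then $(0,\mathbf u^\perp)$ is always symplectically
orthogonal to $E^s$. So a non-zero solution in $E^s$ has
$\delta X=c(\sigma)\mathbf u$. Both $\delta\dot X=\delta\mathbf u$ and
$\dot{\mathbf u}$ are orthogonal to $\mathbf u$, so $c$ is constant. The
solution decays, so $c=0$, and again we have a vertical solution.
\end{proof}

The last lemma estimates the set where two sheets are close.

\begin{lemma}\label{l:sublevel}
Let $\kappa$ be large, let $h$ be a fixed negative power of $\kappa$, and let
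$h_1,\vartheta\geq h$. Let $f$ be a real function on $\R^2$ with
$|\partial^\alpha f|\leq C_\alpha\kappa^{C_1|\alpha|}$. Then
$$\meas\{|x'|\leq1:\ |f|\leq2h_1,\ |\nabla f|\geq\vartheta\}
\leq C'\kappa^{C_1+1}h_1/\vartheta .$$
\end{lemma}

\begin{proof}
It is enough to consider the part where $|\partial_1f|\geq\vartheta/2$. Fix
$x_2$ and split $[-1,1]$ into intervals of length at most $\kappa^{-C_1-1}$.
On each of them $f$ is within $h^2$ in $C^1$ of its Taylor polynomial $q$ of a
fixed degree $l$. The set in question is contained in
$\{|q|\leq3h_1,\ |q'|\geq\vartheta/3\}$. There are at most $l$ intervals of
monotonicity of $q$, and in each of them this set has measure at most
$18h_1/\vartheta$. Summing over the intervals and integrating in $x_2$ proves
the lemma.
\end{proof}

\end{document}
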